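# Hölder continuity of topological entropy for smooth surface diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Topological entropy is known to be continuous on the space of $C^\infty$ diffeomorphisms of a closed surface. We prove that it is locally Hölder continuous wherever it is positive. In particular, this holds in the Hénon family. The result extends to $C^r$ diffeomorphisms with large entropy, to the pressure of small potentials, and to an open class of diffeomorphisms in higher dimensions. The proof adapts the scheme of closed paths and uniform pruning that Gao used for the biaccessibility dimension of polynomials.

## 1. Introduction

Throughout, $M$ is a closed connected Riemannian manifold of dimension $m\ge2$, and $d(g,g')=\sup_x d(gx,g'x)$. All measures are invariant Borel probability measures. An ergodic measure is *hyperbolic* if it has no zero Lyapunov exponent.

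### 1.1. Previous results

Topological entropy is continuous on $\mathrm{Diff}^\infty(M)$ when $m=2$. Lower semicontinuity is due to Katok [Ka], and upper semicontinuity to Yomdin [Y1] and Newhouse [Ne]. To state the best extensions, put
$$R_q(f)=\lim_{n\to\infty}\tfrac1n\log\|\wedge^qDf^n\|_\infty,\qquad R_0(f)=0,$$
and let $R_{\rm sec}(f)$ be the second largest of $R_0(f),\dots,R_{m-1}(f)$.

- Burguet [Bu] proved $C^r$ continuity at surface diffeomorphisms with $h_{\rm top}(f)\ge R_1(f)/r$.
- Burguet, Liao and Tong [BLT] recently proved $C^\infty$ continuity in any dimension where $h_{\rm top}>R_{\rm sec}$.

These theorems give no modulus of continuity. The problem of finding one goes back at least to Yomdin [Y2], who obtained a modulus of upper semicontinuity for analytic surface maps. Burguet, Liao and Yang [BLY] developed this further. Their estimates rest on the decay of the tail entropy at scale $\epsilon$. This is $O(\log|\log\epsilon|/|\log\epsilon|)$ for analytic surface maps and can be arbitrarily slow for $C^\infty$ maps, so it yields no power law.

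Hölder estimates are known in one-dimensional dynamics: see Guckenheimer [Gu] for unimodal families with positive entropy, Dobbs and Mihalache [DM] for the quadratic family, and Kewarth [Ke] for core entropy. To my knowledge, no power-law modulus was known for surface diffeomorphisms with positive entropy, even in the Hénon family.

### 1.2. New results

**Theorem A.** *Let $f$ be a $C^\infty$ diffeomorphism of a closed surface with $h_{\rm top}(f)>0$. There are a $C^\infty$ neighbourhood $\mathcal U$ of $f$ and constants $C,\alpha>0$ such that*
$$|h_{\rm top}(g)-h_{\rm top}(g')|\le C\,d(g,g')^\alpha\qquad\text{for all }g,g'\in\mathcal U .$$

We prove more. For a compact set $W\subset M$ and a continuous map $g$, let $\mathcal M_W(g)$ be the set of $g$-invariant measures carried by $W$. Put
$$P_W(g,\varphi)=\sup_{\nu\in\mathcal M_W(g)}\Big(h(g,\nu)+\int\varphi\,d\nu\Big),\qquad h_W(g)=P_W(g,0).$$
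The set $W$ is *isolating* for a diffeomorphism $f$ if $\mathrm{Inv}(f,W)=\bigcap_{n\in\mathbb Z}f^nW$ lies in the interior of $W$. The whole manifold is isolating, and $h_M=h_{\rm top}$.

**Theorem B.** *Let $f\in\mathrm{Diff}^r(M)$, $1<r\le\infty$, and let $W$ be isolating for $f$. Assume one of the following:*

- *(a) $m=2$ and $h_W(f)>R_1(f)/r$;*
- *(b) $r=\infty$, $W=M$ and $h_{\rm top}(f)>R_{\rm sec}(f)$.*

*Then there are a $C^r$ neighbourhood $\mathcal U$ of $f$ and $C,\alpha,\delta_0,c_0>0$ such that*
$$P_W(g',\varphi)\ge P_W(g,\varphi)-C\,d(g,g')^\alpha$$
*for every $g\in\mathcal U$, every continuous map $g':M\to M$ with $d(g,g')\le\delta_0$, and every $1$-Lipschitz function $\varphi$ with $|\varphi|\le c_0$.*

After shrinking $\mathcal U$, we may exchange $g$ and $g'$ whenever both lie in $\mathcal U$. So $P_W(\cdot,\varphi)$ is Hölder continuous on $\mathcal U$, and Theorem A follows from case (a).

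**Corollary C.** *The entropy of the Hénon map $H_{a,b}(x,y)=(1-ax^2+y,\,bx)$, $ab\ne0$, on its set of bounded orbits is locally Hölder continuous in $(a,b)$ wherever it is positive.*

**Corollary D.** *In Theorem A, suppose that $f$ is topologically transitive, and let $\mu_f$ be its measure of maximal entropy. For $g$ near $f$, every measure of maximal entropy of $g$ is at $1$-Wasserstein distance $O(d(f,g)^{\alpha/2})$ from $\mu_f$.*

Section 6 shows, for isolated sets on the sphere, that the exponent in Theorem B cannot be universal and that the conclusion fails at zero entropy. We do not determine the optimal exponent at a given $f$.

Apart from classical results, Theorems A and B(a) and Corollary C use one input. This is the entropic continuity of Lyapunov exponents of Buzzi, Crovisier and Sarig [BCS1], in the form proved in [Bu]. Theorem B(b) uses the preprint [BLT], and Corollary D uses the preprint [BCS2]. These inputs are stated in Section 5.

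### 1.3. Method

Gao [Gao] proves continuity of the biaccessibility dimension in three steps:

1. Express the invariant as the growth rate of closed paths in a graph.
2. Turn closed paths at one vertex into a horseshoe.
3. Prune the horseshoe with bounds independent of the map, so that it can be transferred between nearby maps in either direction.

We follow this scheme. Our graph has a bounded number of vertices, and its edges are hyperbolic orbit segments. Closed paths whose edges have length at most $n$ survive perturbations of size $e^{-Cn}$.

Gao's pruning loses entropy $O(\log n/n)$ at return time $n$, which is too much for a power law. Our main point is that removing the edges longer than $n$ loses only $O(e^{-cn})$, uniformly in the map. To show this, we split each closed path into loops of short edges and a closed *skeleton* containing the long edges. Skeletons generate horseshoes with poor hyperbolicity, so they have a definite entropy deficit. This deficit pays for recording where the path was cut.

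The local tools are variants of Pliss times, of Liao's shadowing of quasi-hyperbolic strings (see [Gan]), and of constructions of Katok [Ka] and Sarig [Sa]. The idea of deriving an entropy gap from continuity of exponents comes from [BCS2].

## 2. A quantitative criterion

A *splitting* is a triple $p=(x,E,F)$ with $E\oplus F=T_xM$. A diffeomorphism $g$ acts on splittings through $Dg$. Call $p$ *$\chi$-good* for $g$ if
$$|Dg\,v|\le e^{-\chi}|v|\quad(v\in E),\qquad |Dg\,v|\ge e^{\chi}|v|\quad(v\in F),$$
and *$\chi$-bad* otherwise. For a typical point $x$ of a hyperbolic measure, $p(x)=(x,E^s(x),E^u(x))$ denotes the Oseledets splitting.

**Theorem 2.1.** *Fix $M$ and positive numbers $\beta,\chi,\Lambda,H,B,c,\rho_0$ with $\beta\le1$ and $\chi\le\Lambda$. Put $\theta=\beta\chi/(256\Lambda)$. There are $C,\delta_0>0$ and $\alpha\in(0,1)$, depending only on these data, with the following property.*

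*Let $g$ be a diffeomorphism with $\|Dg^{\pm1}\|\le e^\Lambda$ whose derivative has $\beta$-Hölder constant at most $H$ in a fixed atlas. Let $W$ be compact, let $h_0\in\mathbb R$, and assume:*

> **(H)** *Every ergodic $\nu\in\mathcal M_W(g)$ with $h(g,\nu)>h_0$ is hyperbolic and satisfies $\nu\{x:p(x)\text{ is }2\chi\text{-bad}\}<\theta$.*

*Let $\mu$ be ergodic with $h(g,\mu)\ge h_0+4c$, and suppose that $W$ contains the $\rho_0$-neighbourhood of $\operatorname{supp}\mu$. Let $\varphi$ be $B$-Lipschitz with $|\varphi|\le c$. Then every continuous $g'$ with $d(g,g')\le\delta_0$ satisfies*
$$P_W(g',\varphi)\ge h(g,\mu)+\int\varphi\,d\mu-C\,d(g,g')^\alpha .$$

Sections 3 and 4 prove this theorem. In them, "good" and "bad" mean $\chi$-good and $\chi$-bad, and constants depend only on the data. Put
$$\kappa=\frac\chi4,\qquad \eta=8\theta,\qquad \omega=2\Lambda\eta=\frac{\beta\kappa}4 .$$

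## 3. The graph and its realization

### 3.1. Strings and chains

Given a splitting $p=(x,E,F)$, write $v=v^s+v^u$ with $v^s\in E$ and $v^u\in F$. Set $|v|_p=\max(|v^s|,|v^u|)$. If $p$ is good, then
$$e^\Lambda|v|\ge|Dg\,v|\ge e^\chi|v^u|-e^{-\chi}(|v|+|v^u|).$$
Hence $|v|_p\le K|v|$, where $K=1+(e^\Lambda+1)/(e^\chi-e^{-\chi})$. The splittings satisfying this last inequality form a compact space that does not depend on $g$.

Let $\delta>0$ be a small constant, fixed in §3.3. Partition this space into finitely many Borel *cells*, say $V$ of them. Take the cells so small that, for $(x,E,F)$ and $(x',E',F')$ in one cell:

- $d(x,x')\le\delta$;
- some linear map $I:T_xM\to T_{x'}M$ sends $E$ isometrically onto $E'$, sends $F$ isometrically onto $F'$, and satisfies $\|I-D_0(\exp_{x'}^{-1}\circ\exp_x)\|\le\delta$.

This is possible by compactness: define $I$ by matching nearby orthonormal bases of the summands.

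For a sequence of splittings $(p_j)$, let $b[i,j]$ be the number of bad terms with index in $[i,j]$. A *string* of length $\ell\ge1$ is a sequence $p_j=g^jp_0$, $0\le j\le\ell$, based at points of $\operatorname{supp}\mu$, such that
$$b[0,j]\le\eta j\quad\text{and}\quad b[j,\ell]\le\eta(\ell-j)\qquad(0\le j\le \ell).$$
In particular, $p_0$ and $p_\ell$ are good.

Let $\Gamma$ be the directed graph whose vertices are the cells and whose edges are the strings. A string goes from the cell of $p_0$ to the cell of $p_\ell$. The *length* of a path is the sum of the lengths of its edges.

Writing the strings of a path one after another gives a sequence $p_j=(x_j,E_j,F_j)$. The times at which a string begins or ends are the *junctions*. At a junction between two strings, $p_j$ is the first term of the outgoing string. A *jump* is a time $j$ with $p_j\ne gp_{j-1}$; every jump is a junction. Let $d_j$ be the distance from $j$ to the set of junctions. A *chain* is a bi-infinite path.

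### 3.2. Adapted norms

Fix a chain. If $a$ is a junction, summing over strings shows that there are at most $\eta|j-a|$ bad times between $a$ and $j$, inclusive. Taking $a$ nearest to $i$ or to $j$ gives
$$b[i,j]\le\eta\big(j-i+\min(d_i,d_j)\big)\qquad(i\le j).\tag{1}$$

Let $A_j:T_{x_j}M\to T_{x_{j+1}}M$ be $Dg(x_j)$, followed by the map $I$ if $j+1$ is a jump. It sends $E_j$ to $E_{j+1}$ and $F_j$ to $F_{j+1}$. Put $a_j=e^{-\chi}$ if $p_j$ is good, and $a_j=e^\Lambda$ otherwise. Then $\|A_j|_{E_j}\|$ and $\|(A_j|_{F_j})^{-1}\|$ are at most $a_j$. Define
$$w^s_j=\sup_{k\ge0}e^{2\kappa k}a_j\cdots a_{j+k-1},\qquad w^u_j=\sup_{k\ge0}e^{2\kappa k}a_{j-k}\cdots a_{j-1}.$$
By (1), each of these products of $k$ factors $a_i$ is at most $e^{-4\kappa k+\omega(k+d_j)}$. Thus
$$1\le w_j^s,\,w_j^u\le e^{\omega d_j}.\tag{2}$$

Set $\|v\|_j=\max(w_j^s|v^s|,\,w_j^u|v^u|)$. Since $w_j^s\ge e^{2\kappa}a_jw^s_{j+1}$ and $w^u_{j+1}\ge e^{2\kappa}a_jw_j^u$, we have
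$$\|A_jv^s\|_{j+1}\le e^{-2\kappa}\|v^s\|_j,\qquad \|A_jv^u\|_{j+1}\ge e^{2\kappa}\|v^u\|_j.\tag{3}$$

Moving along the string from $j$ towards the nearest junction, one meets a good splitting after $k\le\eta d_j$ steps. Hence $|v|_{p_j}\le Ke^{2\Lambda k}|v|\le Ke^{\omega d_j}|v|$. Together with (2), this gives
$$\tfrac12|v|\le\|v\|_j\le Ke^{2\omega d_j}|v|.\tag{4}$$

### 3.3. Choice of constants

First choose $\varepsilon>0$, depending only on $\chi$ and $\Lambda$, with
$$e^{-2\kappa}+3\varepsilon\le e^{-\kappa},$$
and small enough for the last step of Lemma 3.3. This inequality also gives $e^{-\kappa}+3\varepsilon\le1$ and $e^{2\kappa}-\varepsilon\ge e^\kappa$.

For small $\delta$, the maps $g_j=\exp_{x_{j+1}}^{-1}\circ\, g\circ\exp_{x_j}$ are defined on balls of a uniform radius. Their derivatives have a uniform $\beta$-Hölder constant $H'$.

If $j+1$ is not a jump, then $g_j(0)=0$ and $Dg_j(0)=A_j$. If it is a jump, then $|g_j(0)|\le\delta$, $\|Dg_j(0)-A_j\|\le e^\Lambda\delta$ and $d_j\le1$. Since $\beta\kappa=4\omega$, for small $\rho$ and $|v|\le10\rho e^{-\kappa d_j}$ we obtain
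$$\|Dg_j(v)-A_j\|\le\big(H'(10\rho)^\beta+e^{\Lambda+4\omega}\delta\big)e^{-4\omega d_j}.$$
By (4), passing to the adapted norms costs a factor of at most $2Ke^{2\omega(d_j+1)}$. We can therefore fix $\rho$, and then $\delta$, so that
$$\|Dg_j(v)-A_j\|\le\varepsilon_j:=\varepsilon e^{-\omega d_j}\qquad\text{whenever }|v|\le10\rho e^{-\kappa d_j},\tag{5}$$
both in the Riemannian norms and in the adapted norms. We also require
$$2\rho<\rho_0,\qquad 2Ke^\kappa\delta\le\varepsilon\rho.\tag{6}$$
Finally, we take $\rho$ so small that the exponential maps are $(1+\varepsilon)$-bi-Lipschitz on balls of radius $20e^\Lambda\rho$. The number $V$ is now fixed and depends only on the data.

### 3.4. Three lemmas on chains

**Lemma 3.1 (realization).** *Let $D:\mathbb Z\to[0,\infty)$ be $1$-Lipschitz, with $D_j\ge d_j$ for all $j$ and $D_j=0$ at jumps. Let $g'$ be continuous with $d(g,g')\le\delta e^{-2\kappa D_j}$ for all $j$. Then there are points $z_j$, $j\in\mathbb Z$, with*
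$$g'z_j=z_{j+1},\qquad d(z_j,x_j)\le2\rho e^{-\kappa D_j}.$$
*In particular, all $z_j$ lie in $W$.*

*Proof.* Put $\rho_j=\rho e^{-\kappa D_j}$. Define $g'_j$ in the same way as $g_j$, and set $e_j(v)=g'_j(v)-A_jv$.

Suppose that $\|v\|_j\le\rho_j$, so that $|v|\le2\rho_j$. By (5),
$$\|g_j(v)-g_j(0)-A_jv\|_{j+1}\le\varepsilon\rho_j.$$
The vector $g_j(0)$ vanishes unless $j+1$ is a jump. In that case $D_j\le1$, so $\|g_j(0)\|_{j+1}\le K\delta\le\varepsilon\rho_j$. By (4) and (6),
$$\|g'_j(v)-g_j(v)\|_{j+1}\le Ke^{2\omega(D_j+1)}\cdot2\delta e^{-2\kappa D_j}\le\varepsilon\rho_j .$$
Hence $\|e_j(v)\|_{j+1}\le3\varepsilon\rho_j$.

On the compact convex set $\prod_j\{v_j:\|v_j\|_j\le\rho_j\}$, define a continuous map $\Psi$ by
$$(\Psi v)^s_j=A_{j-1}v^s_{j-1}+e_{j-1}(v_{j-1})^s,\qquad(\Psi v)^u_j=A_j^{-1}\big(v^u_{j+1}-e_j(v_j)^u\big).$$
By (3), these components have norms at most $(e^{-2\kappa}+3\varepsilon)\rho_{j-1}$ and $e^{-2\kappa}(\rho_{j+1}+3\varepsilon\rho_j)$. Both numbers are at most $\rho_j$. The Schauder–Tychonoff theorem gives a fixed point, which satisfies $v_{j+1}=g'_j(v_j)$. Take $z_j=\exp_{x_j}v_j$. ∎

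The next two lemmas use a cone estimate. Suppose that $u_{j+1}=C_ju_j$, where $\|C_j-A_j\|\le\varepsilon_j$ in the adapted norms. Write $\sigma_j=\|u_j^s\|_j$ and $\tau_j=\|u^u_j\|_j$. By (3),
$$\sigma_{j+1}\le e^{-2\kappa}\sigma_j+\varepsilon_j\|u_j\|_j,\qquad \tau_{j+1}\ge e^{2\kappa}\tau_j-\varepsilon_j\|u_j\|_j.\tag{7}$$
It follows that:

- **(U)** if $\tau_j\ge\sigma_j$, then $\tau_{j+1}\ge\sigma_{j+1}$ and $\|u_{j+1}\|_{j+1}\ge e^\kappa\|u_j\|_j$;
- **(S)** if $\tau_j<\sigma_j$, then $\tau_{j-1}<\sigma_{j-1}$ and $\|u_{j-1}\|_{j-1}\ge e^\kappa\|u_j\|_j$.

**Lemma 3.2 (expansivity).** *Suppose that the chain has no jumps and that $0$ and $L$ are junctions. If $d(g^jy,x_j)\le10\rho e^{-\kappa d_j}$ for $0\le j\le L$, then*
$$d(g^jy,x_j)\le10K\rho\, e^{-\kappa\min(j,L-j)}\qquad(0\le j\le L).$$

*Proof.* The vectors $u_j=\exp_{x_j}^{-1}(g^jy)$ satisfy $u_{j+1}=C_ju_j$ with $C_j=\int_0^1Dg_j(su_j)\,ds$. By (5), the cone estimate applies. Thus
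$$\|u_j\|_j\le\max\big(e^{-\kappa j}\|u_0\|_0,\ e^{-\kappa(L-j)}\|u_L\|_L\big).$$
Now use (4) with $d_0=d_L=0$. ∎

**Lemma 3.3 (bad times persist).** *Suppose that $d(g^jz,x_j)\le2\rho e^{-\kappa d_j}$ for all $j\in\mathbb Z$. Suppose also that $T_zM=E^s\oplus E^u$, where vectors of $E^s$ have bounded forward orbits and vectors of $E^u$ have bounded backward orbits. If $p_j$ is $\chi$-bad, then $g^j(z,E^s,E^u)$ is $2\chi$-bad.*

*Proof.* Put $v_j=\exp_{x_j}^{-1}(g^jz)$, $C_j=Dg_j(v_j)$ and $\Phi_j=D\exp_{x_j}(v_j)$. Then $\Phi_{j+1}C_j=Dg\,\Phi_j$. For $0\ne u\in T_zM$, the cone estimate applies to $u_j=\Phi_j^{-1}Dg^ju$. Note that $\varepsilon_{j\pm k}\le\varepsilon_je^{\kappa k}$, and set $\gamma=\varepsilon e^\kappa/(1-e^{-\kappa})$.

Let $u\in E^s$. By (4), $\|u_j\|_j$ is bounded along the positive junctions. So (U) forces $\tau_j<\sigma_j$ for all $j$, and the norms decrease by (S). Iterating the second inequality in (7) gives
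$$\tau_j\le\sum_{k\ge0}e^{-2\kappa(k+1)}\varepsilon_{j+k}\,\sigma_j\le\gamma e^{-\omega d_j}\sigma_j .$$
By (2), $|u_j^u|\le\gamma|u_j^s|$.

Let $u\in E^u$. Now (S) forces $\tau_j\ge\sigma_j$ for all $j$, and the norms increase. The first inequality in (7) gives
$$\sigma_j\le\sum_{k\ge1}e^{-2\kappa(k-1)}\varepsilon_{j-k}\,\tau_j\le\gamma e^{-\omega d_j}\tau_j.$$
Hence $|u^s_j|\le\gamma|u_j^u|$.

So $\Phi_j^{-1}Dg^jE^s$ projects injectively to $E_j$, and $\Phi_j^{-1}Dg^jE^u$ projects injectively to $F_j$. The dimensions add up to $m$, so both projections are onto. Every unit vector $v$ in $E_j$ (respectively $F_j$) is therefore within $\gamma$ of some $u_j$ with $u\in E^s$ (respectively $E^u$).

By (5), the ratio
$$\frac{|Dg^{j+1}u|}{|Dg^ju|}=\frac{|\Phi_{j+1}C_ju_j|}{|\Phi_ju_j|}$$
differs from $|A_jv|=|Dg(x_j)v|\in[e^{-\Lambda},e^\Lambda]$ by a factor $1+O(\varepsilon)$. The implied constant depends only on $\chi$ and $\Lambda$. For small $\varepsilon$ this factor lies in $(e^{-\chi},e^\chi)$. Taking for $v$ a vector that makes $p_j$ bad proves the lemma. ∎

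## 4. Counting and pruning closed paths

Fix an integer $n\ge4V$ and a continuous map $g'$ with
$$d(g,g')\le\delta e^{-2\kappa n}.\tag{8}$$
Write $P'=P_W(g',\varphi)$. An edge is *short* if its length is at most $n$, and *long* otherwise.

### 4.1. Two kinds of horseshoe

Call a closed path of length $T$ *defective* if at least $\theta T$ of the splittings $p_0,\dots,p_{T-1}$ are bad.

**Lemma 4.1.** *Consider the defective closed paths with a given base vertex, a given length $T$ and a given set of junctions. They can be partitioned into at most $e^{h_0T}$ classes such that any two paths in one class satisfy*
$$d(x_j,x'_j)\le10\rho e^{-\kappa d_j}\qquad(0\le j<T).$$

*Proof.* Call two such paths separated if $d(x_j,x_j')>5\rho e^{-\kappa d_j}$ for some $0\le j<T$. It suffices to show that every family of $Q$ pairwise separated paths has $Q\le e^{h_0T}$. A maximal family then gives the partition.

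Each sequence $\mathbf i\in\{1,\dots,Q\}^{\mathbb Z}$ defines a chain by concatenation. All these chains have the same $T$-periodic function $d_j$. Consider the compact set
$$Y=\big\{(\mathbf i,z):\ d(g^jz,x_j(\mathbf i))\le2\rho e^{-\kappa d_j}\text{ for all }j\in\mathbb Z\big\}.$$
By Lemma 3.1, applied to $g$ itself with $D_j=d_j$, the set $Y$ projects onto the full shift. By separation, $z$ determines $\mathbf i$. Hence the projection $Z\subset M$ of $Y$ is a compact $g^T$-invariant set that factors onto the full $Q$-shift.

Suppose that $Q>e^{h_0T}$. Then $Z$ carries a $g^T$-ergodic measure $\nu'$ of entropy greater than $h_0T$. The measure $\nu=\frac1T\sum_{j<T}g^j_*\nu'$ is $g$-ergodic, is carried by $W$, and has entropy greater than $h_0$. By (H) it is hyperbolic, so Lemma 3.3 applies to $\nu'$-almost every $z$.

It follows that $p(g^jz)$ is $2\chi$-bad for at least $\theta T$ times $j\in[0,T)$. Therefore $\nu\{x:p(x)\text{ is }2\chi\text{-bad}\}\ge\theta$, contradicting (H). ∎

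A *short loop* is a closed path of short edges that is a true orbit segment, that is, $p_j=g^jp_0$ throughout. Its total length can be arbitrarily large.

**Lemma 4.2.** *There is a constant $C_1\ge1$ with the following property. The short loops with a given base vertex and a given length $t$ can be partitioned into classes $\mathcal C$ such that any two loops in one class satisfy*
$$d(x_j,x_j')\le10\rho e^{-\kappa D_j},\qquad D_j=\min(j,t-j,n)\qquad(0\le j<t),$$
*and such that*
$$\sum_{\mathcal C}\ \sup_{\mathcal C}\ \exp\sum_{j<t}\varphi(x_j)\ \le\ C_1\exp\big(t(P'+C_1e^{-\kappa n})\big).$$

*Proof.* We may assume that such loops exist. Call two of them separated if $d(x_j,x_j')>5\rho e^{-\kappa D_j}$ for some $0\le j<t$. Choose a maximal separated family. It is finite by compactness, say with $Q$ members, and its members have $\varphi$-sums $s_1,\dots,s_Q$. Assign every loop to a member from which it is not separated. This defines the classes.

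Extend $D$ periodically. A concatenation of members of the family has jumps only in $t\mathbb Z$, and it satisfies $d_j\le D_j$. By (8), Lemma 3.1 realizes it by an orbit of $g'$.

Argue as in Lemma 4.1, using only the times $j\ge0$. We obtain a compact set $Z$ with $g'^{\,t}Z\subset Z$ that factors onto the one-sided full $Q$-shift. The orbit of each point of $Z$ stays within $2\rho e^{-\kappa D_j}$ of its concatenation, and hence in $W$.

Lift the Bernoulli measure with weights proportional to $e^{s_i}$ to a $g'^{\,t}$-invariant measure on $Z$. Averaging its first $t$ images gives an element of $\mathcal M_W(g')$. Therefore
$$tP'\ge\log\sum_ie^{s_i}-2\rho BS,\qquad S:=\sum_{j<t}e^{-\kappa D_j}\le\frac2{1-e^{-\kappa}}+te^{-\kappa n}.$$
A loop in the $i$-th class has $\varphi$-sum at most $s_i+5\rho BS$. The sum in the statement is thus at most $\exp(tP'+7\rho BS)$, as required. ∎

### 4.2. Coding typical orbits

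By (H), $\mu$ is hyperbolic and $\mu\{x:p(x)\text{ is bad}\}<\theta$. Let $b_x[i,j]$ count the bad splittings among $p(g^ix),\dots,p(g^jx)$. Put
$$G=\{x\in\operatorname{supp}\mu:\ b_x[0,k]\le\eta k\text{ and }b_x[-k,0]\le\eta k\text{ for all }k\ge0\}.$$
If an interval of $k+1$ times contains more than $\eta k$ bad times, then the proportion of bad times in it exceeds $\eta/2$. The maximal ergodic theorem, applied to $g$ and $g^{-1}$, gives
$$\mu(G)\ge1-4\theta/\eta=\tfrac12.$$
So almost every orbit defines a chain without jumps, whose junctions are its visits to $G$. We discard the remaining null set.

**Lemma 4.3.** *An edge of length $\ell$ in such a chain contains at least $\eta(\ell-1)/4$ bad splittings.*

*Proof.* Let $0$ and $\ell$ be consecutive visits to $G$. Each $i\in(0,\ell)$ is an endpoint of an interval of $k+1$ times, for some $k$, that contains more than $\eta k$ bad times. This interval contains no visit to $G$: splitting it at a visit would bound the number of bad times by $\eta k$.

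So $[1,\ell-1]$ is covered by subintervals in which the proportion of bad times exceeds $\eta/2$. A minimal subcover has multiplicity at most two, which gives the bound. ∎

Choose a cell $\mathsf v_0$ for which $G_0=\{x\in G:p(x)\in\mathsf v_0\}$ has positive measure. Fix $\xi>0$, and put
$$X_L=\Big\{x\in G_0\cap g^{-L}G_0:\ \sum_{j<L}\varphi(g^jx)\ge L\Big(\int\varphi\,d\mu-\xi\Big)\Big\}.$$
By ergodicity, $\mu(X_L)\ge\mu(G_0)^2/4$ for infinitely many $L$. Each $x\in X_L$ defines a closed path of length $L$ based at $\mathsf v_0$.

### 4.3. Pruning

Suppose that this closed path has $k$ long edges. Removing them leaves $k+1$ paths of short edges, some possibly empty. Decompose each of these as follows:

1. Follow the path from its initial vertex to its last visit to that vertex. This part is a short loop or is empty.
2. Call the next edge, if there is one, a *connector*.
3. Repeat with the rest of the path.

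The vertices used in step 1 are distinct. So each of the $k+1$ paths yields at most $V$ loops and $V-1$ connectors.

The *skeleton* consists of the long edges and the connectors, in their original order. It is obtained by deleting loops, so it is a closed path based at $\mathsf v_0$. Let $T$ be its length. The *pieces* of the original path are the nonempty loops and the edges of the skeleton. Let $q$ be the number of pieces.

If $k=0$, the whole path is one short loop, so $q=1$ and $T=0$. If $k\ge1$, then $T\ge nk$, and the number of edges of the skeleton is at most
$$k+(k+1)(V-1)\le2Vk\le T/2 .$$
By Lemma 4.3, the skeleton has at least $\eta T/8=\theta T$ bad splittings. **Every nonempty skeleton is therefore defective.** Also, $q\le k+(k+1)(2V-1)\le4Vk$ when $k\ge1$. In both cases,
$$T\ge\frac{n(q-1)}{4V}.\tag{9}$$

The *pattern* of $x$ records the following for each piece: its starting time, its initial vertex, and whether it is a loop or a skeleton edge. There are at most $\binom{L-1}{q-1}(2V)^q$ patterns with $q$ pieces. A pattern determines the length and junctions of the skeleton, and the length and base vertex of each loop.

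Declare $x,y\in X_L$ *equivalent* if they have the same pattern, their skeletons are empty or lie in one class of Lemma 4.1, and corresponding loops lie in one class of Lemma 4.2. Let $N_L$ be the number of equivalence classes. Put
$$P''=P'+C_1e^{-\kappa n},\qquad \bar P=\max(P'',\,h_0+2c).$$
The $\varphi$-sum along a skeleton is at most $cT$. Lemmas 4.1 and 4.2 and inequality (9) give
$$\begin{aligned}
N_L\,e^{L(\int\varphi\,d\mu-\xi)}
&\le\sum_{\text{patterns}}C_1^q\,e^{(h_0+c)T}\,e^{\bar P(L-T)}\\
&\le e^{\bar PL}\sum_{q=1}^L\binom{L-1}{q-1}(2VC_1)^q\,e^{-cn(q-1)/(4V)}\\
&=2VC_1\,e^{\bar PL}\Big(1+2VC_1e^{-cn/(4V)}\Big)^{L-1}.
\end{aligned}\tag{10}$$

### 4.4. Proof of Theorem 2.1

Let $x$ and $y$ be equivalent, and let $d_j$ refer to the chain of $x$. Then
$$d(g^jx,g^jy)\le10\rho e^{-\kappa d_j}\qquad(0\le j\le L).$$
On skeleton edges this is Lemma 4.1. On loops it follows from Lemma 4.2 and $D_j\ge d_j$. At $j=L$ it holds because both splittings lie in $\mathsf v_0$.

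By Lemma 3.2, there is $j_0=j_0(\xi)$ such that $d(g^jx,g^jy)<\xi$ for $j_0\le j\le L-j_0$. Only a bounded number of times remain. So each equivalence class is covered by a number of Bowen $(L,\xi)$-balls that is bounded independently of $L$.

Katok's entropy formula [Ka, Theorem 1.1] states that, for each $a\in(0,1)$,
$$h(g,\mu)=\lim_{\xi\to0}\liminf_{L\to\infty}\frac1L\log \mathcal N(L,\xi,a).$$
Here $\mathcal N(L,\xi,a)$ is the least number of Bowen $(L,\xi)$-balls covering a set of measure at least $a$. Take $a=\mu(G_0)^2/4$ and use (10). We obtain
$$h(g,\mu)+\int\varphi\,d\mu\le\bar P+2VC_1e^{-cn/(4V)}.$$

The left side is at least $h_0+3c$. Choose $n_0\ge4V$ with $2VC_1e^{-cn_0/(4V)}<c$. For $n\ge n_0$ we get $\bar P>h_0+2c$, so $\bar P=P''$. Thus (8) implies
$$P_W(g',\varphi)\ge h(g,\mu)+\int\varphi\,d\mu-C_1e^{-\kappa n}-2VC_1e^{-cn/(4V)} .$$

Put $\delta_0=\delta e^{-2\kappa n_0}$. The case $g'=g$ is trivial. Otherwise, take the largest $n$ satisfying (8). This proves the theorem with
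$$\alpha=\min\Big(\frac12,\ \frac{c}{8V\kappa}\Big).\qquad∎$$

## 5. Proofs of the main results

Let $f$ and $W$ be as in Theorem B, and put $h=h_W(f)$. We show that one fixed iterate of every nearby map satisfies (H), with the same data. Write $\lambda_1\ge\dots\ge\lambda_m$ for the Lyapunov exponents.

### 5.1. Continuity of exponents

**Proposition 5.1.** *There are $u\in\{1,\dots,m-1\}$ and $\chi_0>0$ with the following property. Suppose that $g_k\to f$ in $C^r$, that $\nu_k\in\mathcal M_W(g_k)$ are ergodic, that $\nu_k\to\mu$, and that $\liminf h(g_k,\nu_k)\ge h$. Then:*

1. *$\lambda_u(f,x)\ge\chi_0$ and $\lambda_{u+1}(f,x)\le-\chi_0$ for $\mu$-almost every $x$;*
2. *$\lambda_u(g_k,\nu_k)>0>\lambda_{u+1}(g_k,\nu_k)$ for large $k$;*
3. *$\sum_{i\le u}\lambda_i(g_k,\nu_k)\to\int\sum_{i\le u}\lambda_i(f,x)\,d\mu$.*

*Proof. Case (a).* If $r=\infty$, replace it by a large finite value. Take $u=1$ and $\chi_0=h$. Statement 2 follows from Ruelle's inequality for $g_k$ and $g_k^{-1}$.

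Write $\hat\nu^+$ for the lift of a measure $\nu$ to the projective tangent bundle along its unstable Oseledets direction. The Main Theorem of [Bu] says the following.

> Suppose that $g_k\to f$ in $C^r$, that the $\nu_k$ are ergodic, and that $\hat\nu_k^+\to\hat\mu$. For every $a>R_1(f)/r$ there is a decomposition $\hat\mu=(1-s)\hat\mu_0+s\hat\mu_1^+$ into invariant measures, with $s\in[0,1]$, such that $\limsup h(g_k,\nu_k)\le s\,h(f,\mu_1)+(1-s)a$.

Apply this along any subsequence on which $\hat\nu_k^+$ converges, with $a<h$. If $s>0$, then $\mu_1$ is carried by $W$. So $h\le sh+(1-s)a$, which forces $s=1$. Hence $h(f,\mu)=h$ and $\hat\mu=\hat\mu^+$.

Integrating $(x,E)\mapsto\log\|Dg_k|_E\|$ against $\hat\nu_k^+$ now gives statement 3. Almost every ergodic component of $\mu$ has entropy $h$, so Ruelle's inequality gives statement 1.

*Case (b).* The following is proved in [BLT]; see §1.2 there, in particular items (2) and (4) of the "Stable SPR" theorem.

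> The set of $C^\infty$ diffeomorphisms with $h_{\rm top}>R_{\rm sec}$ is open, and $h_{\rm top}$ is continuous on it. If $g_k\to f$ in this set, $\nu_k\to\mu$ and $h(g_k,\nu_k)\to h_{\rm top}(f)$, then $\mu$ has maximal entropy, and the integrated sum of the positive exponents of $\nu_k$ converges to that of $\mu$.

By the continuity assertion, our hypothesis gives $h(g_k,\nu_k)\to h$. It remains to prove statements 1 and 2.

Let $\nu$ be ergodic for a diffeomorphism $g$, with $h(g,\nu)>R_{\rm sec}(g)\ge0$, and suppose that it has $u$ positive exponents. Ruelle's inequality for $g^{\pm1}$ gives $1\le u\le m-1$ and
$$R_u(g)\ge\lambda_1+\dots+\lambda_u\ge h(g,\nu).$$
So $u$ is the unique index in $[0,m-1]$ with $R_u(g)>R_{\rm sec}(g)$. Since $\lambda_1+\dots+\lambda_q\le R_q(g)$ for every $q$, we get
$$\lambda_u\ge h(g,\nu)-R_{\rm sec}(g),\qquad-\lambda_{u+1}\ge h(g,\nu)-R_{\rm sec}(g).$$
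When $u=m-1$, the second inequality comes instead from Ruelle's inequality for $g^{-1}$.

Applying this to the ergodic components of $\mu$ gives statement 1 with $\chi_0=h-R_{\rm sec}(f)$. Each $R_q$ is upper semicontinuous, so the same argument applies to $\nu_k$ for large $k$, with the same $u$. This gives statement 2. ∎

### 5.2. Uniformity

Fix $\Lambda_0\ge\chi_0$ with $\|Df^{\pm1}\|<e^{\Lambda_0}$.

**Proposition 5.2.** *For every $\theta>0$ there are $N\ge1$, $\zeta>0$ and a $C^r$ neighbourhood $\mathcal U$ of $f$ with the following property. Let $g\in\mathcal U$, and let $\nu'$ be a $g^N$-ergodic measure on $\mathrm{Inv}(g,W)$ with $h(g^N,\nu')>N(h-\zeta)$. Then $\nu'$ is hyperbolic, and*
$$\nu'\{x:\ p(x)\text{ is }(N\chi_0/2)\text{-bad for }g^N\}<\theta .$$

*Proof.* Otherwise there are counterexamples $(g_k,\nu_k')$ with $N=k$, $\zeta=1/k$ and $g_k\to f$. The measure $\nu_k=\frac1k\sum_{i<k}(g_k^i)_*\nu'_k$ is $g_k$-ergodic, is carried by $W$, and has entropy greater than $h-1/k$. Pass to a subsequence with $\nu_k\to\mu$. By Proposition 5.1, $\nu_k$ and $\nu_k'$ are hyperbolic for large $k$, with $\dim E^u=u$.

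For such $k$, define
$$\psi_{k,n}=\big(n\chi_0+\log\|Dg_k^n|_{E^s}\|\big)^++\big(n\chi_0+\log\|(Dg_k^n|_{E^u})^{-1}\|\big)^+ .$$
These functions are subadditive in $n$ along orbits of $g_k$, and $0\le\psi_{k,n}\le4\Lambda_0n$.

Let $l_1\ge\dots\ge l_m$ be the logarithms of the singular values of $Dg_k^n(x)$. Let $l'_1\ge\dots\ge l'_u$ and $l'_{u+1}\ge\dots\ge l'_m$ be the corresponding numbers for its restrictions to $E^u$ and $E^s$. The min-max principle gives $l_i'\le l_i$ for $i\le u$, and $l_i'\ge l_i$ for $i>u$. Also,
$$\psi_{k,n}\le(n\chi_0+l_{u+1})^++(n\chi_0-l_u)^++\sum_i|l_i-l_i'| .$$

With respect to $\nu_k$, both $\sum_il_i$ and $\sum_il_i'$ have integral $n\sum_i\lambda_i$, while $\sum_{i\le u}l'_i$ has integral $n\sum_{i\le u}\lambda_i$. Hence
$$\int\sum_i|l_i-l_i'|\,d\nu_k=2\int\sum_{i\le u}(l_i-n\lambda_i)\,d\nu_k .$$
For fixed $n$, the $l_i$ depend continuously on the map and the point. Statement 3 of Proposition 5.1 gives
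$$\limsup_k\frac1n\int\psi_{k,n}\,d\nu_k\le\int\Big[\Big(\chi_0+\frac{l_{u+1}}n\Big)^++\Big(\chi_0-\frac{l_u}n\Big)^++2\sum_{i\le u}\Big(\frac{l_i}n-\lambda_i\Big)\Big]d\mu,$$
where the right side refers to $f$. By Oseledets' theorem, bounded convergence and statement 1, the right side tends to $0$ as $n\to\infty$.

Cut $[0,k)$ into blocks of length $n$ and two shorter end pieces, and average over the $n$ possible offsets. Subadditivity gives
$$\psi_{k,k}\le8\Lambda_0n+\frac1n\sum_{i<k}\psi_{k,n}\circ g_k^i .$$
Therefore
$$\frac1k\int\psi_{k,k}\,d\nu'_k\le\frac{8\Lambda_0n}k+\frac1n\int\psi_{k,n}\,d\nu_k .$$
Letting $k\to\infty$ and then $n\to\infty$ shows that the left side tends to $0$. But $\psi_{k,k}>k\chi_0/2$ on the bad set, which has $\nu_k'$-measure at least $\theta$. This is a contradiction. ∎

### 5.3. Proof of Theorem B

Put $\beta=\min(1,r-1)$. Apply Proposition 5.2 with $\theta=\beta\chi_0/(1024\Lambda_0)$ to obtain $N$, $\zeta$ and $\mathcal U$. Set
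$$\chi=\frac{N\chi_0}4,\quad\Lambda=N\Lambda_0,\quad h_0=N(h-\zeta),\quad c_0=\frac\zeta8,\quad c=Nc_0,\quad B=Ne^{N\Lambda_0}.$$
Then $\theta=\beta\chi/(256\Lambda)$, as Theorem 2.1 requires.

Since $W$ is isolating, we can choose $\rho_0$ so that the closed $2\rho_0$-neighbourhood $W'$ of $\mathrm{Inv}(f,W)$ satisfies $f^iW'\subset\operatorname{int}W$ for $0\le i<N$. The same inclusions hold for every continuous map that is $C^0$-close to $f$. Shrink $\mathcal U$ so that they hold on $\mathcal U$, and so that for all $g\in\mathcal U$:

- $\|Dg^{\pm1}\|\le e^{\Lambda_0}$;
- $Dg^N$ has $\beta$-Hölder constant at most a fixed number $H$;
- $\mathrm{Inv}(g,W)$ lies in the $\rho_0$-neighbourhood of $\mathrm{Inv}(f,W)$.

Every measure in $\mathcal M_{W'}(g^N)$ is carried by $\mathrm{Inv}(g,W)$. So $g^N$ satisfies (H) on $W'$ for every $g\in\mathcal U$.

Let $\varphi$ be as in Theorem B. The function $\varphi_N=\sum_{i<N}\varphi\circ g^i$ is $B$-Lipschitz and satisfies $|\varphi_N|\le c$. Since $g$ is $e^{\Lambda_0}$-Lipschitz, we have $d(g^i,g'^{\,i})\le B\,d(g,g')$ for $i\le N$. When $d(g,g')$ is small, averaging measures over $N$ iterates gives
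$$P_{W'}(g'^{\,N},\varphi_N)\le N P_W(g',\varphi)+NB\,d(g,g').$$

Let $\mu\in\mathcal M_W(g)$ be ergodic with $h(g,\mu)\ge h-\zeta/2$. An ergodic component $\mu'$ of $\mu$ under $g^N$ has entropy $Nh(g,\mu)\ge h_0+4c$, and $\int\varphi_N\,d\mu'=N\int\varphi\,d\mu$. Theorem 2.1, applied to $g^N$, $W'$, $\mu'$ and $\varphi_N$, yields
$$P_W(g',\varphi)\ge h(g,\mu)+\int\varphi\,d\mu-C\,d(g,g')^\alpha\qquad\text{if }d(g,g')\le\delta_0.\tag{11}$$
Here $C$, $\alpha$ and $\delta_0$ are independent of $g\in\mathcal U$, of $\mu$ and of $\varphi$.

First use (11) with $g=f$ and $\varphi=0$. After shrinking $\mathcal U$, it shows that $h_W(g)>h-\zeta/8$ on $\mathcal U$. Thus $P_W(g,\varphi)>h-\zeta/4$ for $g\in\mathcal U$. Ergodic measures that nearly attain this supremum have entropy greater than $h-\zeta/2$, so (11) applies to them. Taking the supremum proves Theorem B. ∎

### 5.4. Proofs of the corollaries

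*Proof of Corollary C.* Along a bounded orbit, $S=\sup_j|x_j|$ satisfies $|a|S^2\le1+(1+|b|)S$. So one closed disc $W$ contains in its interior all bounded orbits for all parameters near a given $(a_0,b_0)$.

By the disc theorem [Pa], $H_{a_0,b_0}|_W$ extends to a diffeomorphism $f$ of $S^2=\mathbb R^2\cup\{\infty\}$. Let $\psi$ be a smooth compactly supported function on $\mathbb R^2$ that equals $1$ on $f(W)$. Put
$$f_{a,b}=\big(\mathrm{id}+\psi\cdot(H_{a,b}\circ H_{a_0,b_0}^{-1}-\mathrm{id})\big)\circ f .$$
Near $(a_0,b_0)$, this is a smooth family of diffeomorphisms that agrees with $H_{a,b}$ on the isolating set $W$. Apply Theorem B(a) with $r=\infty$. ∎

*Proof of Corollary D.* Let $\varphi$ be $1$-Lipschitz with $|\varphi|\le\operatorname{diam}M$. For a transitive $C^\infty$ surface diffeomorphism with positive entropy, the effective intrinsic ergodicity theorem of [BCS2] gives a constant $C_2$ such that
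$$\Big|\int\varphi\,d\nu-\int\varphi\,d\mu_f\Big|\le C_2\sqrt{h_{\rm top}(f)-h(f,\nu)}$$
for all such $\varphi$ and all $f$-invariant $\nu$. Hence
$$P_M(f,t\varphi)\le h_{\rm top}(f)+t\int\varphi\,d\mu_f+\tfrac14C_2^2t^2.$$
If $\mu_g$ has maximal entropy for $g$, then $P_M(g,t\varphi)\ge h_{\rm top}(g)+t\int\varphi\,d\mu_g$. For small $t>0$, Theorems A and B therefore give
$$t\Big(\int\varphi\,d\mu_g-\int\varphi\,d\mu_f\Big)\le\tfrac14C_2^2t^2+2C\,d(f,g)^\alpha .$$
Take $t=d(f,g)^{\alpha/2}$ and use Kantorovich–Rubinstein duality. ∎

## 6. Sharpness

**Proposition 6.1.** *For each $A\ge10$ there are a smooth family $(f_t)$ of diffeomorphisms of $S^2$ and isolating sets $W,W_0$ for $f_0$ such that, for $t=2A^{-n}$ and all large $n$,*
$$h_W(f_0)=\log2,\qquad h_W(f_t)\ge\log2+\tfrac14(t/2)^{\log9/\log A},$$
$$h_{W_0}(f_0)=0,\qquad h_{W_0}(f_t)\ge\frac{\log2}{2n+1}.$$

Since $d(f_t,f_0)=O(t)$, the exponent of Theorem B at $(f_0,W)$ is at most $\log9/\log A$. This is arbitrarily small for large $A$. At $(f_0,W_0)$, where the entropy vanishes, no Hölder estimate holds.

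*Proof.* Consider the disjoint rectangles
$$\Delta_i=\{|x-\tfrac i2|\le\tfrac1A,\ |y|\le1\}\quad(i=0,1),\qquad \Delta_2=\{|x-\tfrac14|\le\tfrac1A,\ |y|\le\tfrac1A\}.$$
Define
$$f_t(x,y)=\big(A(x-\tfrac i2),\ \tfrac i2+\tfrac yA\big)\ \text{ on }\Delta_i\ (i=0,1),\qquad f_t(x,y)=\big(t-(x-\tfrac14)^2-y,\ x\big)\ \text{ on }\Delta_2 .$$
These are orientation-preserving embeddings with disjoint images. By the disc theorem, $f_0$ extends to a diffeomorphism of $S^2$. For small $t$, extend $f_t$ by composing $f_0$ with the flow of a vector field that equals $\partial_x$ near $f_0\Delta_2$ and vanishes near $f_0(\Delta_0\cup \Delta_1)$. Put $W=\Delta_0\cup \Delta_1\cup \Delta_2$ and $W_0=\Delta_0\cup \Delta_2$.

Along a full $f_0$-orbit in $W$, both coordinates are nonnegative. Indeed, a negative $x$ would grow without bound in forward time, and a negative $y$ in backward time. So the orbit can meet $\Delta_2$ only at $(\frac14,0)$, which is homoclinic to the origin.

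Thus $\mathrm{Inv}(f_0,W)$ is a two-branch affine horseshoe together with one homoclinic orbit, and $\mathrm{Inv}(f_0,W_0)$ is the origin together with that orbit. These sets lie in the interiors of $W$ and $W_0$, and their entropies are $\log 2$ and $0$.

Now let $t=2A^{-n}$, and let $(i_j)$ be a bi-infinite concatenation of the words $0$, $1$ and $0^n20^n$. Let $k_j$ be the number of initial zeros in $i_ji_{j+1}\dots$, and let $k'_j$ be that number for $i_{j-1}i_{j-2}\dots$. Consider the compact convex set of sequences with
$$0\le x_j\le A^{-k_j},\qquad0\le y_j\le A^{-k'_j}.$$
It is mapped continuously into itself by the substitution
$$(x_j,y_{j+1})\leftarrow\begin{cases}\big(\tfrac{i_j}2+\tfrac{x_{j+1}}A,\ \tfrac{i_j}2+\tfrac{y_j}A\big)&\text{if }i_j\in\{0,1\},\\[3pt]\big(\tfrac14+\sqrt{t-x_{j+1}-y_j},\ x_j\big)&\text{if }i_j=2.\end{cases}$$
A fixed point exists by the Schauder–Tychonoff theorem. It is an $f_t$-orbit with $(x_j,y_j)\in \Delta_{i_j}$ for all $j$.

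Finite concatenations of the three words are uniquely decodable. Hence $h_W(f_t)\ge\log s$, where $s\in(2,3)$ solves $2s^{-1}+s^{-(2n+1)}=1$. Then $s=2+s^{-2n}\ge2+9^{-n}$, which gives the first bound. Using only the words $0^{2n+1}$ and $0^n20^n$ gives the second. ∎

## References

[BCS1] J. Buzzi, S. Crovisier, O. Sarig, *Continuity properties of Lyapunov exponents for surface diffeomorphisms*, Invent. Math. 230 (2022).

[BCS2] J. Buzzi, S. Crovisier, O. Sarig, *Strong positive recurrence and exponential mixing for diffeomorphisms*, arXiv:2501.07455.

[BLT] D. Burguet, G. Liao, Y. Tong, *Entropic continuity of Lyapunov exponents in arbitrary dimension*, arXiv:2611.34165.

[BLY] D. Burguet, G. Liao, J. Yang, *Asymptotic $h$-expansiveness rate of $C^\infty$ maps*, Proc. London Math. Soc. 111 (2015).

[Bu] D. Burguet, *Maximal measure and entropic continuity of Lyapunov exponents for $C^r$ surface diffeomorphisms with large entropy*, Ann. Henri Poincaré 25 (2024); arXiv:2202.07266.

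[DM] N. Dobbs, N. Mihalache, *Diabolical entropy*, Comm. Math. Phys. 365 (2019).

[Gan] S. Gan, *A generalized shadowing lemma*, Discrete Contin. Dyn. Syst. 8 (2002).

[Gao] Y. Gao, *Continuity of biaccessibility dimension for polynomials*, arXiv:2610.22870.

[Gu] J. Guckenheimer, *The growth of topological entropy for one dimensional maps*, in Lecture Notes in Math. 819, Springer, 1980.

[Ka] A. Katok, *Lyapunov exponents, entropy and periodic orbits for diffeomorphisms*, Publ. Math. IHÉS 51 (1980).

[Ke] J. Kewarth, *The local Hölder exponent of core entropy*, arXiv:2611.36712.

[Ne] S. Newhouse, *Continuity properties of entropy*, Ann. of Math. 129 (1989).

[Pa] R. Palais, *Extending diffeomorphisms*, Proc. Amer. Math. Soc. 11 (1960).

[Sa] O. Sarig, *Symbolic dynamics for surface diffeomorphisms with positive entropy*, J. Amer. Math. Soc. 26 (2013).

[Y1] Y. Yomdin, *Volume growth and entropy*, Israel J. Math. 57 (1987).

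[Y2] Y. Yomdin, *Local complexity growth for iterations of real analytic mappings and semicontinuity moduli of the entropy*, Ergodic Theory Dynam. Systems 11 (1991).
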